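\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}

\title{\bf The rank threshold for sampling\\ Burer--Monteiro factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Burer--Monteiro method replaces the matrix variable of a semidefinite program with $m$ constraints by a factor with $N$ columns. For optimization, about $\sqrt{2m}$ columns are enough. We determine, up to a logarithmic factor, how many columns are needed to sample from the Gibbs distribution of the factorized problem or to approximate its partition function. The answer is linear in $m$. For every strictly feasible program with $n\times n$ matrices, both tasks can be done to accuracy $\eps$ in polynomial time once $N\geq C(m+\log(n/\eps))$, at any temperature. Both are NP-hard for $4\leq N\leq m^{1-\delta}$, and under the randomized exponential time hypothesis neither can be done in polynomial time for $4\leq N=o(m/\log m)$. The lower bounds hold already for the $O(N)$ vector spin model, whose ground state is given by a semidefinite program as soon as $N\geq\sqrt{2m}$.

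The algorithm trades the constraints for a weight on Gaussian space. The weight consists of higher-order terms which are small near a typical Gaussian point, so the reweighted measure is close to a strongly log-concave one. The lower bounds use entropy, rather than energy, to confine a vector spin to two antipodal directions.
\end{abstract}

\tableofcontents

\section{Introduction}

Adding parameters is a standard way to make a nonconvex problem tractable. A well understood example is the factorization of Burer and Monteiro \cite{BM}. Given symmetric $n\times n$ matrices $J,A_1,\ldots,A_m$ and $b\in\R^m$, one minimizes $\langle J,YY^\top\rangle$ over $Y\in\R^{n\times N}$ subject to $\mathcal A(YY^\top)=b$, where $\mathcal A(X)_i=\langle A_i,X\rangle$. If $N(N+1)/2>m$, this problem has the same value as its semidefinite relaxation \cite{Bar,Pat}. If moreover the feasible set is smooth and compact, then for almost every $J$ all local minima are global \cite{BVB}.

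In statistics and physics one needs the same problem at positive temperature. Absorbing the inverse temperature into $J$, the Gibbs distribution is
\begin{equation}\label{eq:gibbs}
\Pi(\mathrm dY)=\frac{1}{\mathcal Z}\,e^{-\langle J,YY^\top\rangle}\,\delta\big(\mathcal A(YY^\top)-b\big)\dd Y .
\end{equation}
It is a Gaussian matrix conditioned on $m$ quadratic equations (see Section \ref{sec:delta} for the meaning of $\delta$). We study two tasks.

\begin{problem}\label{p:sample}
Given $J,\mathcal A,b,N$ and $\eps>0$, output a random matrix whose law is within total variation distance $\eps$ of $\Pi$.
\end{problem}

\begin{problem}\label{p:count}
Given the same input, estimate $\mathcal Z$ within a factor $1\pm\eps$.
\end{problem}

The basic example has $m=n$, $A_i=e_ie_i^\top$ and $b_i=1$. The rows $y_1,\ldots,y_n$ of $Y$ are then unit vectors in $\R^N$, with density proportional to $\exp(-\sum_{i,j}J_{ij}\,y_i\cdot y_j)$. We call this the \emph{vector spin model}. It is the $O(N)$ model of statistical physics with arbitrary couplings, and it is also the factorized Max-Cut relaxation.

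For $N\geq n+1$ both problems reduce to log-concave ones. Below the rank $\sqrt{2m}$, hardness can be inherited from optimization. To our knowledge, the worst-case complexity between these two ranks was open. The absence of spurious local minima makes it natural to hope that $N\approx\sqrt{2m}$ is enough for sampling too.

\paragraph{Our contributions.}
We show that this hope fails, and we locate the threshold up to a logarithmic factor.

On the algorithmic side, we solve both problems in polynomial time whenever $N\geq C(m+\log(n/\eps))$ (Theorem \ref{thm:main}). The matrix size $n$ may be much larger than $N$, and nothing is assumed about the data beyond strict feasibility. This follows from a result on general systems of $m$ quadratic equations in which every linear combination of the forms has stable rank at least a large multiple of $m+\log(d/\eps)$, where $d$ is the number of variables (Theorem \ref{thm:stable}).

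On the hardness side, we show that in the vector spin model both problems are NP-hard for $4\leq N\leq n^{1-\delta}$. A polynomial-time algorithm for any $4\leq N=o(n/\log n)$ would refute the randomized exponential time hypothesis (Theorem \ref{thm:hard}). Without any complexity assumption, Langevin dynamics can have an exponentially small spectral gap at rank $n/20$, even on instances with no spurious local minima (Theorem \ref{thm:gap}).

We do not settle the remaining window, in which $N$ lies between order $m/\log m$ and $Cm$.

\section{Previous results}

\paragraph{Results for sampling.}
If $N\geq n+1$, the Gram matrix $X=YY^\top$ has density proportional to $(\det X)^{(N-n-1)/2}e^{-\langle J,X\rangle}$ on an affine slice of the semidefinite cone. This density is log-concave, so general algorithms apply \cite{LV}.

The closest earlier work is by Li and Erdogdu \cite{LE}. They prove a log-Sobolev inequality for the vector spin model at low temperature when there are no spurious local minima. Their constant, and their temperature range, depend on quantitative parameters of the critical points. Theorem \ref{thm:gap} shows that no polynomial bound in terms of $n$ and the size of the couplings alone can hold at all temperatures. Moitra and Risteski \cite{MR} bound mixing times near the manifold of optima in low-rank inference problems. Yu, Zheng, Lu, Menon and Zhang \cite{YZL} construct Langevin schemes on matrices of fixed rank. Sufficient conditions for sampling wide Bayesian neural networks appear in \cite{MB,TJB}.

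\paragraph{Results for optimization and feasibility.}
Slightly above the rank $\sqrt{2m}$, local methods solve the factorized problem in smoothed polynomial time \cite{CM}. For exceptional costs, spurious local minima persist up to rank $n/2$ \cite{OSV}, although the optimum can still be found by semidefinite programming. Talwar \cite{Tal} built families of functions which are easy to optimize and NP-hard to sample. Our lower bound gives such a separation in a standard model.

Barvinok and Rudelson \cite{BR} consider equations $x^\top Q_ix=\tr Q_i$, $i\leq m$, with orthonormal $Q_i$. By Fourier analysis they prove that a solution exists if $\|\sum_iQ_i^2\|\leq\eta/m$ for a small constant $\eta$. They note that they do not know how to find one in polynomial time. For the equations in \eqref{eq:gibbs}, their condition needs $N$ of order $m^2$ in the worst case. Corollary \ref{cor:BR} weakens the condition and gives an algorithm.

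\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|}
\hline
 & rank & guarantee\\
\hline
Log-concave methods \cite{LV} & $N\geq n+1$ & polynomial time\\
Langevin on spheres \cite{LE} & $N\gtrsim\sqrt{2m}$ & low temperature, landscape assumptions\\
\hline
Theorem \ref{thm:main} & $N\geq C(m+\log(n/\eps))$ & polynomial time\\
Theorem \ref{thm:hard} & $4\leq N=o(m/\log m)$ & not polynomial under randomized ETH\\
Theorem \ref{thm:hard} & $4\leq N\leq m^{1-\delta}$ & NP-hard\\
\hline
\end{tabular}
\caption{Sampling from \eqref{eq:gibbs} with $m$ constraints on $n\times n$ matrices.}
\end{table}

\section{Algorithms}\label{sec:alg}

A linear change of variables (Section \ref{sec:proofmain}) turns \eqref{eq:gibbs} into the following normal form. Let $Q_1,\ldots,Q_m$ be real symmetric $d\times d$ matrices, orthonormal for the Frobenius inner product, and let $q\in\R^m$. Put
\[
\Psi(x)=\big(x^\top Q_ix-q_i\big)_{i\leq m},\qquad
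M(x)=[\,Q_1x,\ldots,Q_mx\,],\qquad K(x)=M(x)^\top M(x).
\]
Write $\Lambda_\lambda=\sum_i\lambda_iQ_i$, so that $M(x)\lambda=\Lambda_\lambda x$. Let $\gamma$ denote the standard Gaussian measure on $\R^d$ and also its density. The target is $\hat\nu=\nu/Z$, where
\[
\nu(\mathrm dy)=\gamma(y)\,\delta(\Psi(y))\dd y,\qquad Z=\nu(\R^d).
\]

\subsection{Projection algorithm}
The first routine moves a point $x$ onto $\{\Psi=0\}$ along the columns of $M(x)$. It also returns a weight which corrects the bias of this move. It is only applied to points of an explicit set $G$ (Definition \ref{def:good}).

\begin{algorithm}[H]
\caption{Projection and weight}\label{alg:proj}
\textbf{input:} $x\in G$. \qquad \textbf{output:} a solution $P(x)$ of $\Psi=0$, and a number $W(x)$.
\begin{algorithmic}[1]
\State Starting at $\lambda=0$, iterate $\lambda\leftarrow\lambda+\frac12\Psi(x-M(x)\lambda)$. Call the limit $\lambda(x)$.
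\State With $\lambda=\lambda(x)$, set $y=P(x)=x-M(x)\lambda$ and $H=M(y)^\top M(x)$.
\State Set $W(x)=\frac12(y^\top y-x^\top x)+\lambda^\top\lambda-\log\det(I-\Lambda_\lambda)+\log\det H$.
\end{algorithmic}
\end{algorithm}

\subsection{Sampling algorithm}
The second routine is a Metropolis chain in the unconstrained space $\R^d$. To sample from $\hat\nu$ we take $\alpha=1$ and output $P(X_T)$. Other values of $\alpha$ are used to estimate $Z$.

\begin{algorithm}[H]
\caption{Metropolis chain for the weighted Gaussian}\label{alg:chain}
\textbf{input:} $\alpha\in[0,1]$ and a number of steps $T$. \qquad \textbf{output:} $X_T$.
\begin{algorithmic}[1]
\State Let $U(x)=\frac12|x|^2+\alpha W(x)$. Draw $X_0\sim\gamma$, and report failure if $X_0\notin G$.
\For{$j=0,\ldots,T-1$}
\State Draw $X'\sim N(X_j,\frac1{2d}I)$, and report failure if $X'\notin G$.
\State With probability $\frac12\min(1,e^{U(X_j)-U(X')})$ set $X_{j+1}=X'$. Otherwise set $X_{j+1}=X_j$.
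\EndFor
\end{algorithmic}
\end{algorithm}

\section{Assumptions and notation}

\subsection{Feasibility and stable rank assumptions}

\begin{assumption}[strict feasibility]\label{as:slater}
The matrices $A_i$ are linearly independent. Some $X\succ0$ satisfies $\mathcal A(X)=b$. For some $\omega\in\R^m$, the matrix $S(\omega):=J+\sum_i\omega_iA_i$ is positive definite.
\end{assumption}

Under this assumption the dual barrier $\phi(\omega)=\omega\cdot b-\frac N2\log\det S(\omega)$ has a unique minimizer. We call $\omega$ \emph{centered} if $S(\omega)\succ0$ and $\nabla\phi^\top(\nabla^2\phi)^{-1}\nabla\phi\leq\frac12$ at $\omega$. Centered points lie next to the central path of the semidefinite program. Interior point methods find them in time polynomial in the dimensions and in the logarithm of the usual condition measures \cite{NN}. We treat such a point as part of the input.

For the normal form we use the following condition.

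\begin{assumption}[stable rank $s$]\label{as:stable}
We have $\|\Lambda_\lambda\|\leq|\lambda|/\sqrt s$ for all $\lambda\in\R^m$. Moreover $|q-\mathsf t|\leq1$, where $\mathsf t_i=\tr Q_i$.
\end{assumption}

Since $\|\Lambda_\lambda\|_F=|\lambda|$, this forces $s\leq d$. The assumption remains true when $s$ is decreased.

\subsection{Conditioning on equations}\label{sec:delta}
Let $\Phi$ be a smooth map into $\R^m$. We write $\delta(\Phi(x))\dd x$ for surface measure on the regular zeros of $\Phi$, divided by $\sqrt{\det(D\Phi\,D\Phi^\top)}$. Let $\varphi_\tau$ be a smooth probability density on $\R^m$ supported in the ball of radius $\tau$. Suppose that $h$ is continuous, has compact support, and that $D\Phi$ is onto at every zero of $\Phi$ in this support. The coarea formula then gives
\begin{equation}\label{eq:delta}
\int h\,\delta(\Phi)\dd x=\lim_{\tau\to0}\int h\,\varphi_\tau(\Phi)\dd x .
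\end{equation}

\subsection{Other notation}
We write $|\cdot|$ for the Euclidean or Hermitian norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. The symbol $\top$ never includes complex conjugation, so $\Psi$, $M$ and $K$ are polynomial maps on $\Cx^d$. The letters $c,C$ denote positive absolute constants which may change from line to line. We assume $0<\eps<\frac12$.

Algorithms use real arithmetic, elementary functions and Gaussian random numbers. The iteration in Algorithm \ref{alg:proj} gains two bits per step (Lemma \ref{lem:proj}), and we state total variation bounds for its limit. Stopping it after $O(j+\log(d/\eps))$ steps changes each acceptance probability by at most $\eps/T$ and moves the output by at most $2^{-j}$.

\section{Main results}

\subsection{Main theorems for sampling and hardness}

\begin{theorem}[sampling and integration]\label{thm:main}
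Suppose that Assumption \ref{as:slater} holds and that $N\geq C(m+\log(n/\eps))$. Then $0<\mathcal Z<\infty$. Given a centered point, Problem \ref{p:sample} can be solved in time $\mathrm{poly}(n,m,N,\log\frac1\eps)$. Problem \ref{p:count} can be solved with probability at least $\frac34$ in time $\mathrm{poly}(n,m,N,\frac1\eps)$.
\end{theorem}

This is a special case of the next statement.

\begin{theorem}[quadratic systems of large stable rank]\label{thm:stable}
Suppose that Assumption \ref{as:stable} holds with $s\geq C(m+\log(d/\eps))$. Then $0<Z\leq1$. For some $T=O(d(m+\log(d/\eps)))$, the point $P(X_T)$ given by Algorithms \ref{alg:proj} and \ref{alg:chain} with $\alpha=1$ has law within total variation distance $\eps$ of $\hat\nu$. With probability at least $\frac34$, one can estimate $Z$ within a factor $1\pm\eps$ in time $\mathrm{poly}(d,m,\frac1\eps)$.
\end{theorem}

Our lower bound rules out even very inaccurate algorithms. Call an algorithm a \emph{weak sampler} if its output $\hat Y$ can be coupled with $Y\sim\Pi$ so that, with probability at least $\frac12$, every row of $\hat Y-Y$ has norm at most $\frac1{10}$.

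\begin{theorem}[hardness]\label{thm:hard}
Let $N(n)\geq4$ be computable in time $\mathrm{poly}(n)$. Consider the vector spin model with $n$ spins in $\R^{N(n)}$ and integer couplings of absolute value at most $n^C$. Suppose that some randomized polynomial-time algorithm is a weak sampler, or estimates $\mathcal Z$ within a factor $2$ with probability $\frac34$.
\begin{enumerate}
\item[(a)] If $N(n)\leq n^{1-\delta}$ for a fixed $\delta>0$ and all large $n$, then $\mathrm{NP}=\mathrm{RP}$.
\item[(b)] If $N(n)=o(n/\log n)$, then the randomized exponential time hypothesis is false.
\end{enumerate}
\end{theorem}

Here $m=n$. These instances satisfy Assumption \ref{as:slater}, and damped Newton steps on $\phi$ find a centered point for them in polynomial time. So Theorems \ref{thm:main} and \ref{thm:hard} concern the same computational problem.

\subsection{Applications}

\paragraph{Langevin dynamics on benign landscapes.}
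The spectral gap of Langevin dynamics on a product of spheres is the infimum of $\int|\nabla f|^2\dd\Pi/\mathrm{Var}_\Pi f$ over nonconstant Lipschitz functions $f$.

\begin{theorem}\label{thm:gap}
Let $N\geq4$ and $n\geq20N$. There is an integer matrix $J$, with entries at most $n^C$ in absolute value, such that the following holds. For every symmetric $J'$ with $\sum_{i,j}|J'_{ij}-J_{ij}|\leq1$, the vector spin model with couplings $J'$ has spectral gap at most $Ce^{-n/40}$.
\end{theorem}

If also $N(N+1)/2>n$, then by \cite{BVB} almost every such $J'$ has no spurious local minima.

\paragraph{Bayesian quadratic networks.}
Consider the network $f(x)=\sum_{j=1}^N(w_j\cdot x)^2$ with independent standard Gaussian priors on $w_1,\ldots,w_N\in\R^m$. Condition on $f(x_i)=1$ for $m$ linearly independent inputs $x_i$. Finding the most probable weights is a semidefinite program once $N\geq\sqrt{2m}$. In contrast, Theorem \ref{thm:hard} implies that sampling this posterior is NP-hard at every width $4\leq N\leq m^{1-\delta}$; see Remark \ref{rem:net}.

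\paragraph{Solving quadratic equations.}
\begin{corollary}\label{cor:BR}
If Assumption \ref{as:stable} holds with $s\geq Cm$, then $\Psi(y)=0$ has a real solution. A randomized algorithm finds a point within distance $\eps$ of one in expected time $\mathrm{poly}(d,m,\log\frac1\eps)$.
\end{corollary}

Since $\Lambda_\lambda^2\preceq|\lambda|^2\sum_iQ_i^2$, the condition $\|\sum_iQ_i^2\|\leq\eta/m$ of \cite{BR} gives $s\geq m/\eta$. Thus, for small enough $\eta$, the corollary answers the algorithmic question raised there.

\section{Technical overview}

\subsection{Proof for sampling}

\paragraph{Trading the constraints for a weight.}
Draw $y\sim\hat\nu$ and an independent Gaussian vector $\lambda\in\R^m$, and set $x=(I-\Lambda_\lambda)^{-1}y$. The $m$ coordinates of $\lambda$ restore the $m$ dimensions removed by the constraints, so $x$ has a density on $\R^d$. We show that on a typical set this density is proportional to $e^{-W}\gamma$, and that $y=P(x)$. The change of variables is a finite-dimensional form of the Faddeev--Popov identity \cite{FP}. Projection along constraint gradients is also the basic step of manifold samplers such as \cite{ZHG}.

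\paragraph{Bounding the weight.}
The law of $\lambda$ is chosen so that the terms of first and second order in $W$ nearly cancel. What remains is small when $K(x)$ is close to the identity. This fails at worst-case points, but it holds at a Gaussian point once $s$ is a large multiple of $m$. We bound $W$ on a complex neighborhood of such points. Cauchy's estimate then bounds its Hessian, with no need to differentiate the implicit function $\lambda(x)$.

\paragraph{Staying in the good set.}
We extend $W$ from the good set to a function on $\R^d$ with a small Hessian. This gives a strongly log-concave measure, used only in the analysis. A chain for this measure, started from $\gamma$, stays warm and so rarely proposes a point outside the good set. Until it does, it coincides with Algorithm \ref{alg:chain}. Such comparisons with an auxiliary chain on a good set are used, for example, by Mangoubi and Vishnoi \cite{MV}.

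We must also show that $\hat\nu$ itself gives little mass to the bad set. This needs an argument, because conditioning favors points at which $K$ is nearly singular. We combine exponential tilting with the Fourier transform of a system of quadratic forms, which is the main tool of \cite{BR}.

\subsection{Proof for hardness}

\paragraph{Turning a vector into a bit.}
The lower bound exploits the same preference for singular points. Let $a,v$ be unit vectors and $x=a\cdot v$. Require a third unit vector to be orthogonal to both. Integrating it out leaves a weight proportional to $(1-x^2)^{-1/2}$. With $p$ such vectors, the density of $x$ becomes $(1-x^2)^{(N-3-p)/2}$. For $p\geq N-1$ this is not integrable at $x=\pm1$. A softened version of the constraint therefore forces $v\approx\pm a$, although all values of $x$ have the same minimal energy. Physicists call this mechanism order by disorder \cite{VBCC,MC}.

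\paragraph{Coupling the bits.}
Orthogonality can be enforced by pair couplings, because $3z+4a$ has length $5$ exactly when the unit vectors $z$ and $a$ are orthogonal. One bit thus costs $O(N)$ spins, and $n$ spins can carry about $n/N$ bits. We couple the bits antiferromagnetically to encode Max-Cut, as in other reductions based on gadgets with two phases \cite{Sly}.

\section{Defining the good set}\label{sec:good}

In Sections \ref{sec:good}--\ref{sec:proofstable}, Assumption \ref{as:stable} is in force. We fix a sufficiently small absolute constant $r\in(0,\frac1{100})$. \emph{In these sections the constants $c$, $C$ and those in $O(\cdot)$ do not depend on $r$.} We assume $s\geq r^{-4}m$ and put $R=r\sqrt s$. Then
\begin{equation}\label{eq:small}
m\leq rR^2,\qquad R\leq rR^2,\qquad s\geq72m .
\end{equation}
Because $r$ is small, $e^{CrR^2}e^{-cR^2}\leq e^{-cR^2/2}$. We use this repeatedly.

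\begin{definition}\label{def:good}
The good set is
\[
G=\{x\in\R^d:\ |\Psi(x)|<R,\ \ \|K(x)-I\|<r\}.
\]
Let $\Omega$ be the set of real points at distance less than $R$ from $G$. Let $\mathcal N$ be the set of points of $\Cx^d$ at distance less than $4R$ from $G$.
\end{definition}

Splitting $\lambda\in\Cx^m$ into real and imaginary parts gives
\begin{equation}\label{eq:norms}
\|\Lambda_\lambda\|\leq2|\lambda|/\sqrt s,\qquad\text{and hence}\qquad \|M(w)\|\leq2|w|/\sqrt s\quad\text{for } w\in\Cx^d .
\end{equation}

\section{Bounding the mass outside the good set}

\begin{lemma}\label{lem:mgf}
Let $B$ be real symmetric with $\|B\|\leq\frac14$. For $\mathfrak m=\gamma$ and for $\mathfrak m=\nu$,
\[
\int e^{x^\top Bx}\dd\mathfrak m\leq\exp\big(\tr B+2\|B\|_F^2\big).
\]
In particular $Z\leq1$.
\end{lemma}

\begin{proof}
Let $V=(I-2B)^{-1}$, so that $\frac23I\preceq V\preceq2I$. The measure $e^{x^\top Bx}\gamma$ equals $\det(I-2B)^{-1/2}$ times $N(0,V)$. Since $-\log(1-t)\leq t+t^2$ for $|t|\leq\frac12$, this prefactor is at most $\exp(\tr B+2\|B\|_F^2)$. This proves the claim for $\gamma$.

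Next we show that under $N(0,V)$ the vector $\Psi$ has a density bounded by $1$. Its characteristic function at $\lambda$ has modulus $\prod_j(1+4\sigma_j^2)^{-1/4}$, where the $\sigma_j$ are the eigenvalues of $V^{1/2}\Lambda_\lambda V^{1/2}$. We have $\sum_j\sigma_j^2\geq\frac49|\lambda|^2$ and $\sigma_j^2\leq4|\lambda|^2/s$. By concavity of $t\mapsto\log(1+4t)$,
\[
\sum_j\log(1+4\sigma_j^2)\geq\frac{\sum_j\sigma_j^2}{4|\lambda|^2/s}\,\log\Big(1+\frac{16|\lambda|^2}{s}\Big)\geq\frac s9\log\Big(1+\frac{16|\lambda|^2}{s}\Big).
\]
Put $\kappa=s/36\geq2m$. By Fourier inversion, the density is at most
\[
(2\pi)^{-m}\int_{\R^m}\Big(1+\frac{16|\lambda|^2}{s}\Big)^{-\kappa}\dd\lambda
=(2\pi)^{-m}\Big(\frac{\pi s}{16}\Big)^{m/2}\frac{\Gamma(\kappa-m/2)}{\Gamma(\kappa)}
\leq\Big(\frac9{4\pi}\Big)^{m/2}\leq1 .
\]
Here we used $(\log\Gamma)'(t)\geq\log(t-1)$ and $\kappa-m/2-1\geq\kappa/4$.

It follows that $\int e^{x^\top Bx}\varphi_\tau(\Psi)\dd\gamma\leq\det(I-2B)^{-1/2}$ for every $\tau$. Insert a continuous cutoff $0\leq\chi\leq1$ with compact support in the open set where $M$ has rank $m$, and apply \eqref{eq:delta}. Letting $\chi$ increase to $1$ on that set proves the claim for $\nu$.
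\end{proof}

\begin{lemma}\label{lem:tail}
We have $\gamma(G^c)\leq e^{-cR^2}$ and $\nu(G^c)\leq e^{-cR^2}$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be a $\frac14$-net of the unit sphere of $\R^m$ with $|\mathcal U|\leq9^m$.

If $\|K(x)-I\|\geq r$, then $|x^\top\Lambda_u^2x-1|\geq r/2$ for some $u\in\mathcal U$. Take $B=\pm t\Lambda_u^2$ with $t=rs/8$. Then $\tr B=\pm t$, $\|B\|_F^2\leq t^2/s$ and $\|B\|\leq r/8$. By Lemma \ref{lem:mgf} and Markov's inequality, each of these $2|\mathcal U|$ one-sided events has mass at most $\exp(-tr/2+2t^2/s)=e^{-R^2/32}$ under both measures.

The condition on $\Psi$ always holds under $\nu$. Under $\gamma$, suppose that $|\Psi(x)|\geq R$. Then $|\Psi(x)+q-\mathsf t|\geq R/2$, so $x^\top\Lambda_ux-\tr\Lambda_u\geq R/4$ for some $u\in\mathcal U$. Taking $B=\frac R{16}\Lambda_u$, which has norm at most $r$, bounds the probability of this event by $e^{-R^2/128}$.

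The total is at most $3\cdot9^me^{-R^2/128}$, and $m\leq rR^2$.
\end{proof}

\section{Bounding the weight}

For $z\in\Cx^d$ and $\lambda\in\Cx^m$, define
\[
F(z,\lambda)=\Psi(z-M(z)\lambda),\qquad H(z,\lambda)=M(z-M(z)\lambda)^\top M(z).
\]
Since $D\Psi=2M^\top$, we have $\partial_\lambda F=-2H$.

\begin{lemma}[projection]\label{lem:proj}
Let $z\in\mathcal N$. Then $\|M(z)\|\leq1.1$ and $\|K(z)-I\|=O(r)$. For $|\lambda|\leq8R$ we have $\|H(z,\lambda)-I\|=O(r)\leq\frac14$. The equation $F(z,\lambda)=0$ has a unique solution $\lambda(z)$ with $|\lambda|\leq8R$. It satisfies $|\lambda(z)|\leq7R$, is holomorphic in $z$, and is real for real $z$. The iteration in Algorithm \ref{alg:proj} converges to it with ratio at most $\frac14$.
\end{lemma}

\begin{proof}
Write $z=x+w$ with $x\in G$ and $|w|<4R$. Then $\|M(x)\|\leq1.01$, and $\|M(w)\|\leq8r$ by \eqref{eq:norms}. Since $M$ is linear, the bounds on $M(z)$ and $K(z)$ follow. Also
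\[
|\Psi(z)|=|\Psi(x)+2M(x)^\top w+M(w)^\top w|\leq10R .
\]
We have $H(z,\lambda)=K(z)-M(M(z)\lambda)^\top M(z)$, and the last term has norm $O(r)$ by \eqref{eq:norms}. This gives the bound on $H$.

The map $\lambda\mapsto\lambda+\frac12F(z,\lambda)$ has derivative $I-H$, so it is $\frac14$-Lipschitz on the ball $|\lambda|\leq8R$. It sends $0$ to a point of norm at most $5R$, so it maps this ball into the ball of radius $7R$. The contraction principle gives existence, uniqueness and convergence. The iterates are real when $z$ is real. Holomorphy follows from the implicit function theorem.
\end{proof}

We define $P$ and $W$ on $\mathcal N$ by the formulas in Algorithm \ref{alg:proj}. There $\log\det$ means the trace of the power series for the logarithm at $I$. Both functions are holomorphic, and they are real at real points.

\begin{lemma}[size of the weight]\label{lem:weight}
On $\mathcal N$ we have $|W|\leq CrR^2$. At real points within distance $2R$ of $G$, we have $|\nabla W|\leq CrR$ and $\|\nabla^2W\|\leq Cr$.
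\end{lemma}

\begin{proof}
Write $\lambda=\lambda(z)$, $\Lambda=\Lambda_\lambda$, $K=K(z)$ and $y=z-\Lambda z$. The equation $\lambda^\top\Psi(y)=0$ reads
\[
z^\top\Lambda z=\lambda^\top q+2\lambda^\top K\lambda-z^\top\Lambda^3z .
\]
Hence
\[
\tfrac12(y^\top y-z^\top z)=-z^\top\Lambda z+\tfrac12\lambda^\top K\lambda=-\lambda^\top q-\tfrac32\lambda^\top K\lambda+z^\top\Lambda^3z .
\]
By orthonormality of the $Q_i$,
\[
-\log\det(I-\Lambda)=\lambda^\top\mathsf t+\tfrac12\lambda^\top\lambda+\sum_{j\geq3}\tfrac1j\tr\Lambda^j .
\]
Adding the terms of $W$ gives
\[
W=\lambda^\top(\mathsf t-q)+\tfrac32\lambda^\top(I-K)\lambda+z^\top\Lambda^3z+\sum_{j\geq3}\tfrac1j\tr\Lambda^j+\log\det H .
\]
We have $\|\Lambda\|_F=|\lambda|\leq7R$, $\|\Lambda\|\leq14r$ and $|\Lambda z|\leq8R$. The first term is therefore $O(R)$, and the second is $O(rR^2)$. The third is at most $\|\Lambda\|\,|\Lambda z|^2=O(rR^2)$. The fourth is $O(rR^2)$ because $|\tr\Lambda^j|\leq\|\Lambda\|_F^2\|\Lambda\|^{j-2}$. The last is $O(rm)$. By \eqref{eq:small}, the sum is $O(rR^2)$.

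For the derivatives, let $x$ be within distance $2R$ of $G$ and let $v$ be a real unit vector. Apply Cauchy's estimates to $\zeta\mapsto W(x+\zeta v)$ on the disc $|\zeta|\leq R$.
\end{proof}

\begin{lemma}[extension]\label{lem:ext}
There is a function $\tilde W:\R^d\to\R$ which equals $W$ on $\Omega$, satisfies $|\tilde W|\leq CrR^2$, and has a $Cr$-Lipschitz gradient.
\end{lemma}

\begin{proof}
Let $\Omega'$ be the set of real points at distance at least $2R$ from $G$. Prescribe the value and gradient $(W,\nabla W)$ on $\Omega$, and $(0,0)$ on $\Omega'$. We check the hypotheses of Theorem \ref{thm:whitney} with constant $Cr$.

Two points of $\Omega\cup\Omega'$ at distance less than $R$ lie in the same one of the two sets. In $\Omega'$ there is nothing to check. In $\Omega$, the segment between them stays within distance $2R$ of $G$, so the Hessian bound applies. For points at distance at least $R$, the bounds $|W|\leq CrR^2$ and $|\nabla W|\leq CrR$ are enough.

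Let $\tilde W$ be the resulting extension. It vanishes on $\Omega'$. Every other point is within distance $2R$ of $G$, so Taylor's formula gives $|\tilde W|\leq CrR^2$.
\end{proof}

\section{The change of variables}

Let $g(\lambda)=\pi^{-m/2}e^{-|\lambda|^2}$, a probability density on $\R^m$, and let $\mathcal B=\{\lambda\in\R^m:|\lambda|<8R\}$. The map
\[
\Xi(x,\lambda)=((I-\Lambda_\lambda)x,\lambda)
\]
is a diffeomorphism of $\R^d\times\mathcal B$ with Jacobian $\det(I-\Lambda_\lambda)>0$. Let $\mathcal O=\Xi(\Omega\times\mathcal B)$.

\begin{lemma}\label{lem:change}
The map $x\mapsto(P(x),\lambda(x))$ sends the measure $(4\pi)^{-m/2}e^{-W}\gamma$ on $\Omega$ to the restriction of $\nu\otimes g$ to $\mathcal O$. Moreover $Z\geq e^{-CrR^2}$ and $(\hat\nu\otimes g)(\mathcal O)\geq1-e^{-cR^2}$.
\end{lemma}

\begin{proof}
Let $h$ be continuous with compact support in $\mathcal O$. Substituting $(y,\lambda)=\Xi(x,\lambda)$ gives
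\begin{multline*}
\iint h(y,\lambda)\,\gamma(y)\,g(\lambda)\,\varphi_\tau(\Psi(y))\dd y\dd\lambda\\
=\int_\Omega\int_{\mathcal B}h(\Xi(x,\lambda))\,\gamma(x-\Lambda_\lambda x)\,g(\lambda)\det(I-\Lambda_\lambda)\,\varphi_\tau(F(x,\lambda))\dd\lambda\dd x .
\end{multline*}
On $\mathcal O$ the matrix $H=M(y)^\top M(x)$ is invertible, so $M(y)$ has rank $m$. By \eqref{eq:delta}, the left side tends to $\int h\dd(\nu\otimes g)$ as $\tau\to0$.

On the right side, $F(x,\cdot)$ is a diffeomorphism of $\mathcal B$ onto its image, because $\|H-I\|\leq\frac14$ on this convex set. It vanishes at $\lambda(x)$. Substitute $v=F(x,\lambda)$ in the inner integral and use dominated convergence. With $\lambda=\lambda(x)$, the right side tends to
\[
\int_\Omega h(P(x),\lambda)\,\frac{\gamma(P(x))\,g(\lambda)\det(I-\Lambda_\lambda)}{2^m\det H(x,\lambda)}\dd x
=(4\pi)^{-m/2}\int_\Omega h(P(x),\lambda)\,e^{-W(x)}\dd\gamma(x).
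\]
This proves the first claim. Together with Lemmas \ref{lem:tail} and \ref{lem:weight} and \eqref{eq:small}, it gives
\[
Z\geq(4\pi)^{-m/2}e^{-CrR^2}\gamma(G)\geq e^{-C'rR^2}.
\]

Finally, let $y\in G$ and $|\lambda|\leq R/2$, and put $x=(I-\Lambda_\lambda)^{-1}y$. Then $|x-y|\leq(1-r)^{-1}|M(y)\lambda|<R$, so $(y,\lambda)\in\mathcal O$. Therefore
\[
(\hat\nu\otimes g)(\mathcal O^c)\leq\frac{\nu(G^c)}Z+\int_{|\lambda|>R/2}g\dd\lambda\leq e^{CrR^2-cR^2}+2^{m/2}e^{-R^2/8}\leq e^{-c'R^2}.\qedhere
\]
\end{proof}

\section{Proof of the theorem for quadratic systems}\label{sec:proofstable}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Decreasing $s$ if necessary, take $s=r^{-4}(m+\log(d/\eps))$. Then $R^2=r^{-2}(m+\log(d/\eps))$ and $R^2\leq d$. In particular $d/\eps\leq e^{rR^2}$, so any fixed power of $d/\eps$ is absorbed by a factor $e^{-cR^2}$. The bounds $0<Z\leq1$ are in Lemmas \ref{lem:mgf} and \ref{lem:change}.

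\medskip\noindent\textbf{The auxiliary chain.}
For $\alpha\in[0,1]$, let $\mu_\alpha$ be the probability measure proportional to $e^{-\alpha\tilde W}\gamma$. By Lemma \ref{lem:ext}, its potential is $\frac12$-strongly convex with a $2$-Lipschitz gradient, and
\begin{equation}\label{eq:warm}
e^{-CrR^2}\gamma\leq\mu_\alpha\leq e^{CrR^2}\gamma .
\end{equation}
Let $(\tilde X_j)$ be the chain of Algorithm \ref{alg:chain} with $\tilde W$ in place of $W$ and with no failure tests. It is lazy and reversible for $\mu_\alpha$. By Theorem \ref{thm:rwm}, its spectral gap is at least $c/d$. By \eqref{eq:warm}, after $T=\lceil CdR^2\rceil$ steps its law is within total variation distance $e^{-R^2}$ of $\mu_\alpha$.

\medskip\noindent\textbf{Agreement with the algorithm.}
The law of $\tilde X_0$ is at most $e^{CrR^2}\mu_\alpha$. By stationarity of $\mu_\alpha$, the same holds for every $\tilde X_j$. Using \eqref{eq:warm} again, every proposal has law at most $e^{CrR^2}\gamma'$, where $\gamma'=N(0,(1+\frac1{2d})I)$. We have
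\[
\int\Big(\frac{\mathrm d\gamma'}{\mathrm d\gamma}\Big)^2\dd\gamma=\Big(1-\frac1{4d^2}\Big)^{-d/2}\leq2,
\]
so $\gamma'(G^c)\leq\sqrt{2\gamma(G^c)}$. Since $T\leq Cd^2$, Lemma \ref{lem:tail} and a union bound show that the starting point and all proposals lie in $G$ with probability at least $1-e^{-cR^2}$. On this event, Algorithm \ref{alg:chain} and the auxiliary chain coincide when run with the same random numbers. Hence $X_T$ is within total variation distance $e^{-cR^2}$ of $\mu_\alpha$.

\medskip\noindent\textbf{The law of the output.}
By \eqref{eq:warm} and Lemma \ref{lem:tail}, $\mu_1(\Omega)\geq1-e^{-cR^2}$. By Lemma \ref{lem:change}, the map $(P,\lambda)$ sends $\mu_1$ conditioned on $\Omega$ to $\hat\nu\otimes g$ conditioned on $\mathcal O$. The latter event also has probability at least $1-e^{-cR^2}$. So $P(X_T)$ is within total variation distance $Ce^{-cR^2}\leq\eps$ of $\hat\nu$.

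\medskip\noindent\textbf{Estimating $Z$.}
Taking total masses in Lemma \ref{lem:change} gives
\[
Z\cdot(\hat\nu\otimes g)(\mathcal O)=(4\pi)^{-m/2}\,\mu_1(\Omega)\int e^{-\tilde W}\dd\gamma .
\]
It is therefore enough to estimate the last integral within a factor $1\pm\eps/2$. With $\ell=\lceil R^2\rceil$,
\[
\int e^{-\tilde W}\dd\gamma=\prod_{j=0}^{\ell-1}\int e^{-\tilde W/\ell}\dd\mu_{j/\ell},
\]
and each integrand takes values in $[e^{-1},e]$. Estimate each factor by an average over $\lceil C\ell/\eps^2\rceil$ independent samples. For exact samples, the product of the averages is unbiased and has relative variance at most $\eps^2/100$. By Chebyshev's inequality it has the required accuracy with probability at least $0.9$.

We obtain the samples from Algorithm \ref{alg:chain}. Its outputs lie in $G$, where $\tilde W=W$ can be computed. All the samples can be coupled with exact ones except with probability $C\ell^2\eps^{-2}e^{-cR^2}\leq0.1$.
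\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BR}]
Lemmas \ref{lem:tail} and \ref{lem:proj} need only $s\geq r^{-4}m$. Draw Gaussian points until one lies in $G$, and apply Algorithm \ref{alg:proj} to it.
\end{proof}

\section{Proof of main theorem for sampling}\label{sec:proofmain}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\omega$ be centered and $S=S(\omega)$. On the feasible set, $\langle J,YY^\top\rangle=\langle S,YY^\top\rangle-\omega\cdot b$. Substitute $Y=(2S)^{-1/2}X$, and let $x\in\R^d$, $d=nN$, list the columns of $X$. Then $\langle S,YY^\top\rangle=\frac12|x|^2$. The constraints become
\[
x^\top(I_N\otimes\tilde A_i)\,x=b_i,\qquad \tilde A_i=(2S)^{-1/2}A_i(2S)^{-1/2}.
\]
The matrices $I_N\otimes\tilde A_i$ have Gram matrix $\Theta_{ij}=N\langle\tilde A_i,\tilde A_j\rangle$, which is positive definite. Set
\[
Q_i=\sum_j(\Theta^{-1/2})_{ij}\,I_N\otimes\tilde A_j,\qquad q=\Theta^{-1/2}b .
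\]
The $Q_i$ are orthonormal. Every matrix in their span has the form $I_N\otimes A$, and
\[
\|I_N\otimes A\|\leq\|A\|_F=\|I_N\otimes A\|_F/\sqrt N .
\]
Direct differentiation gives $\partial_i\phi(\omega)=b_i-N\tr\tilde A_i$ and $\nabla^2\phi(\omega)=2\Theta$. Hence
\[
|q-\mathsf t|^2=\nabla\phi^\top\Theta^{-1}\nabla\phi\leq1 .
\]
Thus Assumption \ref{as:stable} holds with $s=N$. The substitution carries $\hat\nu$ to $\Pi$, and
\[
\mathcal Z=e^{\omega\cdot b}\,(2\pi)^{d/2}\,\det(2S)^{-N/2}\,(\det\Theta)^{-1/2}\,Z .
\]
Since $\log d=\log n+\log N$, the hypothesis on $N$ with a large enough constant implies that of Theorem \ref{thm:stable}.
\end{proof}

\section{Locking a pair of spins}

From now on all spins are unit vectors in $\R^N$, with $N\geq4$. Let $\beta>0$. A \emph{link} between two spins $a$ and $v$ consists of five new spins $z,u_1,u_2,u_3,u_4$, with energy
\[
\beta\big(|3z+4a-5u_1|^2+|3z-4a-5u_2|^2+|3z+4v-5u_3|^2+|3z-4v-5u_4|^2\big).
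\]
This has the form $\langle J,YY^\top\rangle$, and $J$ is an integer matrix when $\beta$ is an integer.

\begin{lemma}[locking]\label{lem:lock}
Let $0<\xi\leq1$, let $L\geq1$ be an integer, and let $\beta\geq C(N/\xi)^4$. Join $a$ and $v$ by $p=2N+2L$ links. Integrating out the new spins leaves a weight on $(a,v)$ which is an even function of $a\cdot v$. Under this weight, for every $a$,
\[
\mathbb P\big(|v-a|>\xi\ \text{ and }\ |v+a|>\xi\ \big|\ a\big)\leq e^{-L}.
\]
\end{lemma}

\begin{proof}
Put $\tau=\beta^{-1/2}$, so that $\tau\leq1/N$. Expectations are over uniform unit vectors.

\medskip\noindent\textbf{Integrating out one spin $u$.}
Let $t=z\cdot a$ and $\rho=|3z+4a|=\sqrt{25+24t}\in[1,7]$. Then
\[
w(t):=\E_u\,e^{-\beta|3z+4a-5u|^2}=e^{-\beta(\rho-5)^2}\,\psi(10\beta\rho),
\]
where, for a constant $c_N$ depending only on $N$,
\[
\psi(\theta)=\E_u\,e^{-\theta(1-u\cdot e_1)}=c_N\int_0^2e^{-\theta y}\,\big(y(2-y)\big)^{(N-3)/2}\dd y .
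\]
The function $\psi$ is decreasing. Substituting $y\mapsto y/\theta$ shows that $\theta^{(N-1)/2}\psi(\theta)$ is increasing. Therefore
\[
|\log\psi(10\beta\rho)-\log\psi(50\beta)|\leq\tfrac N2|\log\rho-\log5|\leq\tfrac N2|\rho-5| .
\]
Also $2|t|\leq|\rho-5|\leq4|t|$ and $2N|t|\leq1+t^2/\tau^2$. It follows that
\[
-17t^2/\tau^2-1\leq\log\frac{w(t)}{w(0)}\leq-3t^2/\tau^2+1 .
\]
The even function $\bar w(t)=w(t)w(-t)/w(0)^2$ thus satisfies
\begin{equation}\label{eq:bump}
\int_{-1}^1\bar w(t)\dd t\leq C\tau,\qquad\qquad \bar w(t)\geq c\quad\text{for }|t|\leq2\tau .
\end{equation}

\medskip\noindent\textbf{Integrating out $z$.}
Up to a constant factor, one link has weight
\[
f(x)=\E_z\big[\bar w(z\cdot a)\,\bar w(z\cdot v)\big],\qquad x=a\cdot v .
\]
This is even in $x$, because $\bar w$ is even. The first two coordinates of $z$ have joint density $\frac{N-2}{2\pi}(1-z_1^2-z_2^2)^{(N-4)/2}\leq N$. So $(z\cdot a,z\cdot v)$ has density at most $N/\sqrt{1-x^2}$. If $|v\pm a|>\xi$ for both signs, then $1-x^2\geq\xi^2/2$, and \eqref{eq:bump} gives
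\[
f(x)\leq CN\tau^2/\xi .
\]
On the other hand, $z\cdot a$ has a symmetric unimodal density on $[-1,1]$, so $|z\cdot a|\leq\tau$ with probability at least $\tau$. If $|v-a|\leq\tau$, this event implies $|z\cdot v|\leq2\tau$, and \eqref{eq:bump} gives
\[
f(x)\geq c\tau .
\]

\medskip\noindent\textbf{Combining the links.}
The total weight is $f(a\cdot v)^p$. The sphere is covered by at most $(3/\tau)^N$ caps of radius $\tau$, so the cap $\{|v-a|\leq\tau\}$ has measure at least $(\tau/3)^N$. The probability in the lemma is therefore at most
\[
(C_1N\tau/\xi)^p\,(3/\tau)^N
\]
for an absolute constant $C_1$. If $\beta\geq9(C_1N/\xi)^4$, then $C_1N\tau/\xi\leq\sqrt{\tau/3}$. The bound is then at most $(\tau/3)^{p/2-N}=(\tau/3)^L\leq e^{-L}$.
\end{proof}

\section{Proof of main theorem for hardness}

Let $([k],E)$ be a simple graph with $k\geq4$, and let $\mathrm{mc}$ be the size of its maximum cut. Take spins $a,v_1,\ldots,v_k$. Join each $v_i$ to $a$ as in Lemma \ref{lem:lock}, with
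\[
\xi^2=\frac1{2k^3},\qquad L=4k^3,\qquad \beta=\lceil C(N/\xi)^4\rceil=O(N^4k^6).
\]
Call this system $J_0$. Let $J$ be obtained from it by adding the energy
\[
\mathcal H=2k\sum_{\{i,j\}\in E}v_i\cdot v_j .
\]
The number of spins is $1+k+5k(2N+8k^3)\leq11kN+40k^4$. Adding uncoupled spins, we may take the total to be any $n\geq11kN+40k^4$. The couplings are integers bounded by $n^C$. Put $\sigma_i=\mathrm{sign}(a\cdot v_i)$.

\begin{lemma}\label{lem:cut}
Under the Gibbs distribution of $J$, with probability at least $1-e^{-2k}$, the signs $\sigma$ form a maximum cut and $|v_i-\sigma_ia|\leq\xi$ for all $i$. Moreover,
\[
-k\log2-2\ \leq\ \log\frac{\mathcal Z(J)}{\mathcal Z(J_0)}-2k\,(2\,\mathrm{mc}-|E|)\ \leq\ 2 .
\]
\end{lemma}

\begin{proof}
Let $\Pi_0$ be the Gibbs distribution of $J_0$, and let $\mathcal E$ be the event that $|v_i-\sigma_ia|\leq\xi$ for all $i$. Under $\Pi_0$, the $v_i$ are independent given $a$, and each has an even density. So $\sigma$ is uniform on $\{\pm1\}^k$ and independent of $\mathcal E$. By Lemma \ref{lem:lock}, $\Pi_0(\mathcal E^c)\leq ke^{-4k^3}$.

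On $\mathcal E$ we have $|v_i\cdot v_j-\sigma_i\sigma_j|=\frac12|\sigma_iv_i-\sigma_jv_j|^2\leq2\xi^2$. Since $|E|\leq k^2/2$,
\[
\big|\mathcal H-2k\,(|E|-2\,\mathrm{cut}(\sigma))\big|\leq1\qquad\text{on }\mathcal E .
\]
Let $\mathcal H_*=2k(|E|-2\,\mathrm{mc})$. Let $\mathcal F$ be the event that $\mathcal E$ holds and $\sigma$ is a maximum cut. Then $\Pi_0(\mathcal F)\geq2^{-k}e^{-1}$, so
\[
2^{-k}e^{-2}\leq\int_{\mathcal F}e^{\mathcal H_*-\mathcal H}\dd\Pi_0\leq e .
\]
On $\mathcal E\setminus\mathcal F$ we have $\mathcal H_*-\mathcal H\leq1-4k$. Everywhere we have $\mathcal H_*-\mathcal H\leq4k|E|\leq2k^3$. Hence
\[
\int_{\mathcal F^c}e^{\mathcal H_*-\mathcal H}\dd\Pi_0\leq e^{1-4k}+ke^{-2k^3}\leq e^{2-4k}.
\]
The Gibbs distribution of $J$ is proportional to $e^{-\mathcal H}\Pi_0$, so it gives $\mathcal F^c$ probability at most $2^ke^{4-4k}\leq e^{-2k}$. The bounds on the ratio follow from $\mathcal Z(J)/\mathcal Z(J_0)=\int e^{-\mathcal H}\dd\Pi_0$.
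\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Given a graph on $k$ vertices, find the least $n$ with $n\geq11kN(n)+40k^4$, and build $J$ and $J_0$ with $n$ spins.

Suppose first that we have a weak sampler. On the event of Lemma \ref{lem:cut} we have $|a\cdot v_i|\geq0.99$. Errors of norm $\frac1{10}$ in the spins do not change the signs of these inner products. So the sampler yields a maximum cut with probability at least $\frac12-e^{-2k}$.

Suppose instead that we can estimate partition functions. Taking medians, we obtain both $\mathcal Z(J)$ and $\mathcal Z(J_0)$ within a factor $2$ with probability at least $0.9$. By Lemma \ref{lem:cut}, this locates $4k\cdot\mathrm{mc}$ in an interval of length $k\log2+4+4\log2<4k$. So it determines $\mathrm{mc}$.

In both cases Max-Cut is solved in randomized time $\mathrm{poly}(n)$. If $N(n)\leq n^{1-\delta}$, then $n\leq\mathrm{poly}(k)$. If $N(n)=o(n/\log n)$, then for every fixed $\eta>0$ and all large $k$, the value $n=\lceil e^{\eta k}\rceil$ satisfies the required inequality. The least such $n$ is therefore $2^{o(k)}$. Both conclusions now follow from Theorem \ref{thm:maxcut}.
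\end{proof}

\begin{remark}\label{rem:net}
Changing $J$ by a matrix whose entries have total absolute value at most $1$ changes the Gibbs density by a factor between $e^{-2}$ and $e^2$. The reduction for samplers survives any such change.

This gives the claim on quadratic networks. Choose $\omega_0$ with $S=J+\omega_0I\succeq I$, and let the inputs $x_i$ be the columns of $(2S)^{-1/2}$. The vectors $y_i=(w_j\cdot x_i)_{j\leq N}$ have prior density proportional to $e^{-\langle S,YY^\top\rangle}$, and the observations say that $|y_i|=1$. Their posterior is the vector spin model with couplings $J$. Rounding the inputs to polynomially many bits is a change of the permitted size.
\end{remark}

\section{Proof of Theorem \ref{thm:gap}}

\begin{proof}
Join two spins $a,v$ as in Lemma \ref{lem:lock}, with $\xi=1$, with $\beta=\lceil CN^4\rceil$, and with $L=\lfloor(n-2-10N)/10\rfloor\geq n/40$. This uses $2+10N+10L\leq n$ spins. Leave the others uncoupled.

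Let $f=\max(-1,\min(1,2\,a\cdot v))$. The lemma says that $|a\cdot v|<\frac12$ has probability at most $e^{-L}$. On this event $|\nabla f|^2\leq8$. Outside it, $|f|=1$ and $\nabla f=0$ almost everywhere. By evenness $f$ has mean zero. Hence $\int|\nabla f|^2\dd\Pi\leq8e^{-L}$ and $\mathrm{Var}_\Pi f\geq\frac12$, so the gap is at most $16e^{-L}$. Replacing $J$ by $J'$ changes each of these two quantities by a factor of at most $e^2$.
\end{proof}

\appendix
\section{Results used from the literature}

\begin{theorem}[dimension-free Whitney extension \cite{Wel,LeG,AGM}]\label{thm:whitney}
Let $D\subseteq\R^d$, $f:D\to\R$ and $v:D\to\R^d$. Suppose that for all $x,y\in D$,
\[
|f(x)-f(y)-v(y)\cdot(x-y)|\leq\kappa|x-y|^2,\qquad |v(x)-v(y)|\leq\kappa|x-y| .
\]
Then there is a differentiable $\tilde f:\R^d\to\R$ with $\tilde f=f$ and $\nabla\tilde f=v$ on $D$, whose gradient is $C\kappa$-Lipschitz. The constant $C$ is absolute.
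\end{theorem}

\begin{theorem}[special case of {\cite[Theorem 1]{ALPW}}]\label{thm:rwm}
Let $U:\R^d\to\R$ be $\frac12$-strongly convex with a $2$-Lipschitz gradient. The random walk Metropolis chain for $e^{-U}$, with proposal increments $N(0,\frac1{2d}I)$, has spectral gap at least $c/d$.
\end{theorem}

The randomized exponential time hypothesis states that no bounded-error randomized algorithm solves 3-SAT on $k$ variables in time $2^{o(k)}$.

\begin{theorem}[\cite{GJS,IPZ}]\label{thm:maxcut}
Max-Cut on simple graphs is NP-hard. Under the randomized exponential time hypothesis, no bounded-error randomized algorithm solves it on $k$-vertex graphs in time $2^{o(k)}$.
\end{theorem}

The second statement is the standard consequence of the sparsification lemma of \cite{IPZ} and linear-size reductions from 3-SAT to Max-Cut.

\end{document}
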